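```latex
\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tate}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spa}{Spa}

\begin{document}

\title{A Non-Perfectoid Ring with Perfectoid Adic Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any perfectoid field of characteristic zero, we construct a
stably uniform Banach algebra which is not perfectoid although its adic
spectrum $X$ is a perfectoid space.  This disproves the sheafy form of
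a conjecture of Scholze, in contrast with the theorem of Buzzard and
Verberkmoes in characteristic $p$.  The space $X$ is obtained by gluing
two affinoid perfectoid charts along an explicit automorphism of a torus
of infinite dimension.  As a corollary, we get a non-affinoid perfectoid
space of characteristic $p$ which becomes affinoid over every untilt of
characteristic zero of its base field.  We also show that the example is
extremal in two respects.  First, perfectoidness is a local property on
the Berkovich spectrum.  Second, $H^{1}(X,\O_{X}^{+})$ is killed by all
scalars of absolute value less than $|p|^{p/(p-1)}$, and this constant
cannot be increased for a counterexample with two charts.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

A perfectoid space over a perfectoid field $K$ is, by definition, an
adic space covered by adic spectra of perfectoid $K$-algebras.  It is
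natural to ask whether one can recognize a perfectoid algebra from its
spectrum.  In~\cite[Conjecture~2.16]{Scholze13}, Scholze conjectured
that a Banach $K$-algebra $A$ is perfectoid as soon as
$$
X=\Spa(A,A^{+})
$$
is covered by rational subsets $U$ with $\O_{X}(U)$ perfectoid.  Buzzard
and Verberkmoes~\cite{BV18} gave a counterexample in which the presheaf
$\O_{X}$ is not a sheaf.  They also proved that, in characteristic $p$,
the conjecture holds when $A$ is stably uniform, i.e.\ when all its
rational localizations are uniform.  Stable uniformity implies that
$\O_{X}$ is a sheaf (see~\cite{BV18,Mihara16}), and the two conditions
are equivalent under the hypothesis of the conjecture.

The remaining question is thus whether, in characteristic zero, $A$ must
be perfectoid if $\O_{X}$ is a sheaf and $X$ is a perfectoid space.  It
is recorded as open in~\cite[Remark~7.1.3]{SW20} (see
also~\cite{KL15}) and we know of no earlier answer.  It is because of
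this question that the expression ``affinoid perfectoid space'' is
ambiguous.  Here, we reserve it for spectra of perfectoid algebras.

We shall show that the answer is negative.  More precisely, we construct
a stably uniform algebra $A$ whose spectrum $X$ is a perfectoid space
such that
$$
H^{1}(X,\O_{X})=0
\qquad\text{but}\qquad
H^{1}(X^{\flat},\O_{X^{\flat}})\neq 0,
$$
where $X^{\flat}$ is the tilt of $X$.

We begin by fixing our conventions.  Throughout, $K$ is a perfectoid
field of characteristic $0$ and residue characteristic $p$, $K^{\circ}$
is its valuation ring and $\m$ is the maximal ideal of $K^{\circ}$.  The
group $|K^{\times}|=|K^{\flat\times}|$ is $p$-divisible, hence dense in
the positive reals.  We set
$$
\omega=|p|^{1/(p-1)}.
$$
For a Banach algebra $R$, we denote by $\M(R)$ its Berkovich
spectrum~\cite{Berkovich90} and by $R^{\circ}$ its subring of
power-bounded elements.  One says that $R$ is uniform if $R^{\circ}$ is
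bounded.  A uniform algebra will always carry its spectral norm
$$
\norm{g}=\max_{\nu\in\M(R)}|g(\nu)|,
$$
so that $R^{\circ}$ is the closed unit ball.  A Banach $K$-algebra $R$
is perfectoid if it is uniform and if the Frobenius map of $R^{\circ}/p$
is surjective.  The zero algebra is allowed.  For adic spectra and
rational localizations, we refer to~\cite{Huber94}.  We will need the
following results of~\cite{Scholze12}.

\begin{itemize}
\item[(S1)]
(Theorem~5.2, Proposition~5.17.)  Tilting $R\mapsto R^{\flat}$ is an
equivalence between perfectoid algebras over $K$ and over $K^{\flat}$.
There is a functorial multiplicative map $R^{\flat}\to R$,
$a\mapsto a^{\sharp}$.  It preserves norms and induces a ring
isomorphism $R^{\flat\circ}/p^{\flat}\simeq R^{\circ}/p$, where
$p^{\flat}\in K^{\flat}$ has absolute value $|p|$.

\item[(S2)]
(Theorem~6.3.)  Let $V$ be an affinoid perfectoid space over $K$ or
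$K^{\flat}$.  Then $\O_{V}$ is a sheaf, the rational subsets of $V$ are
affinoid perfectoid, compatibly with tilting, and $H^{k}(V,\O_{V}^{+})$
is killed by all scalars of absolute value $<1$ for $k>0$.

\item[(S3)]
(A case of Corollary~6.7.)  If $R$ is a perfectoid $K$-algebra and if
$f\in R$ satisfies $|f|\geq 1$ on $\M(R)$, there is $a\in R^{\flat}$
with $|a^{\sharp}|=|f|$ on $\M(R)$.
\end{itemize}

The paper is organized as follows.

Section~1 contains some estimates for the map $a\mapsto a^{\sharp}$.  We
show that this map is additive to first order for increments of norm
greater than $\omega^{p}$, and that
\begin{equation}\tag{*}
\bigl((1+z)^{p}\bigr)^{\sharp}=1+pz^{\sharp}+(\text{smaller terms})
\end{equation}
when $\omega^{p}<\norm{z}<\omega$.

In Section~2, we study fibre products $B_{1}\times_{B}B_{2}$ of
perfectoid algebras.  We prove that such a product is stably uniform if
$B_{1}\oplus B_{2}\to B$ is onto.  We prove also that it is perfectoid
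if the cokernel of $B_{1}^{\circ}\oplus B_{2}^{\circ}\to B^{\circ}$ is
killed by a scalar of absolute value greater than $\omega^{p}$.

In Section~3, we deduce a corrected form of Scholze's conjecture: a
stably uniform algebra $A$ is perfectoid if every point of $\M(A)$ has a
rational \emph{neighborhood} whose algebra is perfectoid.

Section~4 contains the main construction.  We consider the automorphism
$\sigma$ of a perfectoid torus of characteristic $p$, with coordinates
$x,y,s_{1},s_{2},\dots$, which fixes $x$ and $y$ and satisfies
$$
\sigma(s_{n})=s_{n}\,(1+t^{e_{n}}m_{n}s_{n}^{-p}).
$$
Here $t$ is a pseudo-uniformizer and $m_{n}$ runs through all monomials.
In characteristic $p$, $\sigma$ preserves the constant term with respect
to the $s_{n}$.  In characteristic $0$, on the contrary, (*) shows that
$\sigma(s_{n}^{p})-s_{n}^{p}$ is close to a fixed non-zero multiple of
$m_{n}$ for suitable $e_{n}$, so that $\sigma-1$ is surjective.

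In Section~5, we use $\sigma$ to glue two trivial torus bundles over the
charts $|x|=1$ and $|y|=1$ of the perfectoid bidisc, and we show that
this gives the counterexample.  The idea of killing a cohomology class
by passing to a fibre bundle built from it is classical: it underlies
Jouanolou's device~\cite{Jouanolou73} and Serre's example of a
non-affine Stein surface~\cite[Chapter~VI]{Hartshorne70}.  The point
here is that the same bundle kills every class in characteristic $0$ and
no class of the base in characteristic $p$.

\section{Some estimates for the map $\sharp:R^{\flat}\to R$}

We will repeatedly use the following standard form of the method of
successive approximations.

\begin{lemma}\label{lem:approx}
Let $u:E\to F$ be a continuous linear map of Banach spaces over $K$ or
$K^{\flat}$, with closed unit balls $E^{\circ}$ and $F^{\circ}$.  Let
$c$ be a non-zero scalar and let $0<\theta<1$.  Assume that for any
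$g\in F^{\circ}$ there is $e\in E^{\circ}$ with
$$
\norm{u(e)-cg}\leq\theta|c|.
$$
Then $cF^{\circ}\subset u(E^{\circ})$.  In particular, $u$ is
surjective.
\end{lemma}

\begin{proof}
Choose a scalar $\lambda$ with $\theta\leq|\lambda|<1$.  Starting from
$g_{0}\in F^{\circ}$, we find $e_{k}\in E^{\circ}$ and
$g_{k+1}\in F^{\circ}$ with $cg_{k}=u(e_{k})+c\lambda g_{k+1}$.  Then
$cg_{0}=u(\sum_{k}\lambda^{k}e_{k})$.
\end{proof}

In the rest of this section, $R$ is a perfectoid $K$-algebra.  Note that
$|p|^{2}\leq\omega^{p}=|p|\omega$ and that
\begin{equation}\label{eq:contract}
\omega^{p}<|p|\rho^{1/p}<\rho
\qquad\text{if }\rho>\omega^{p}.
\end{equation}

\begin{lemma}\label{lem:additive}
Assume $\omega^{p}<\rho\leq 1$.  If $a,z\in R^{\flat\circ}$ and
$\norm{z}\leq\rho$, then
$$
\norm{(a+z)^{\sharp}-a^{\sharp}-z^{\sharp}}\leq|p|\rho^{1/p}.
$$
\end{lemma}

\begin{proof}
Set $b=(a^{1/p})^{\sharp}$ and $w=(z^{1/p})^{\sharp}$.  By (S1), we have
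$((a+z)^{1/p})^{\sharp}\equiv b+w$ modulo $pR^{\circ}$.  Taking $p$-th
powers, we get
$$
(a+z)^{\sharp}\equiv(b+w)^{p}\mod p^{2}R^{\circ}.
$$
Moreover, $(b+w)^{p}-a^{\sharp}-z^{\sharp}\in pwR^{\circ}$.  This gives
the result, since $\norm{w}\leq\rho^{1/p}$ and
$|p|^{2}\leq|p|\rho^{1/p}$.
\end{proof}

\begin{lemma}\label{lem:lift}
For any $g\in R^{\circ}$ and any $\rho>\omega^{p}$, there is
$a\in R^{\flat\circ}$ with $\norm{g-a^{\sharp}}\leq\rho$.
\end{lemma}

\begin{proof}
Set $\rho_{0}=1$ and $\rho_{k+1}=|p|\rho_{k}^{1/p}$.  These numbers
belong to $|K^{\times}|$ and decrease to $\omega^{p}$.  We construct
$a_{k}\in R^{\flat\circ}$ with $\norm{g-a_{k}^{\sharp}}\leq\rho_{k}$,
starting from $a_{0}=0$.  Choose $\pi\in K^{\flat}$ with
$|\pi|=\rho_{k}$.  Applying (S1) to $(g-a_{k}^{\sharp})/\pi^{\sharp}$,
we find $z\in\pi R^{\flat\circ}$ with
$$
\norm{g-a_{k}^{\sharp}-z^{\sharp}}\leq|p|\rho_{k}\leq\rho_{k+1}.
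$$
By Lemma~\ref{lem:additive}, we may take $a_{k+1}=a_{k}+z$.
\end{proof}

\begin{proposition}\label{prp:power}
Assume $\omega^{p}<\tau<\omega$.  There is $\theta<1$, depending only on
$K$ and $\tau$, such that
$$
\norm{((1+z)^{p})^{\sharp}-1-pz^{\sharp}}\leq\theta|p|\tau
$$
for any $z\in R^{\flat}$ with $\norm{z}\leq\tau$.
\end{proposition}

\begin{proof}
Set $v=(1+z)^{\sharp}-1$.  Lemma~\ref{lem:additive} gives
$\norm{v-z^{\sharp}}\leq|p|\tau^{1/p}<\tau$, so that $\norm{v}\leq\tau$.
We have $((1+z)^{p})^{\sharp}=(1+v)^{p}$ and
$$
(1+v)^{p}-1-pv-v^{p}\in pv^{2}R^{\circ}.
$$
Hence, the norm to be estimated is at most
$$
\max(|p|^{2}\tau^{1/p},\ \tau^{p},\ |p|\tau^{2}).
$$
Each of these three numbers is less than $|p|\tau$: the first because
$\tau>\omega^{p}$, the second because $\tau<\omega$ and the third
because $\tau<1$.
\end{proof}

\section{Fibre products of perfectoid algebras}

\begin{definition}\label{def:diagram}
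A \emph{perfectoid diagram} is a pair of morphisms of perfectoid
$K$-algebras
$$
B_{1}\xrightarrow{j_{1}}B\xleftarrow{j_{2}}B_{2}.
$$
We associate to it the map
$$
d:B_{1}\oplus B_{2}\to B,\qquad d(b_{1},b_{2})=j_{1}(b_{1})-j_{2}(b_{2}),
$$
and the similar map $d^{\flat}$ for the tilted algebras.  The
\emph{fibre product} and the \emph{defect} of the diagram are
$$
A=\ker d
\qquad\text{and}\qquad
Q=B^{\circ}/d(B_{1}^{\circ}\oplus B_{2}^{\circ}).
$$
\end{definition}

Being a closed subalgebra of $B_{1}\times B_{2}$, the algebra $A$ is
uniform, and we have
$A^{\circ}=A\cap(B_{1}^{\circ}\times B_{2}^{\circ})$.

Recall that, if $f$ and $g$ generate the unit ideal of a Banach algebra
$R$, the algebra $R\tate{f/g}$ of the rational subset $\{|f|\leq|g|\}$
is the quotient of $R\tate{T}$ by the closure of the ideal $(gT-f)$.
The next lemma is well known (compare~\cite{KL15,Mihara16}).

\begin{lemma}\label{lem:closed}
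In this situation, assume $R$ is uniform.  Then, multiplication by
$gT-f$ on $R\tate{T}$ is injective and has a closed image.
\end{lemma}

\begin{proof}
There is $\delta>0$ such that $\max(|f|,|g|)\geq\delta$ on $\M(R)$.  The
Gauss extension to $R\tate{T}$ of any $\nu\in\M(R)$ is multiplicative.
Taking the supremum over $\nu$, we get
$\norm{(gT-f)F}\geq\delta\norm{F}$ for any $F\in R\tate{T}$.
\end{proof}

\begin{proposition}\label{prp:stablyuniform}
Consider a perfectoid diagram for which $d$ is surjective, and let $A$
be its fibre product.
\begin{itemize}
\item[(a)]
If $f$ and $g$ generate the unit ideal of $A$, the sequence
$$
0\to A\tate{f/g}\to B_{1}\tate{f/g}\oplus B_{2}\tate{f/g}
\to B\tate{f/g}\to 0
$$
is exact.
\item[(b)]
The algebra $A$ is stably uniform.
\end{itemize}
\end{proposition}

\begin{proof}
(a) By the open mapping theorem, null sequences of $B$ lift to null
sequences of $B_{1}\oplus B_{2}$.  Therefore, the sequence
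$$
0\to A\tate{T}\to B_{1}\tate{T}\oplus B_{2}\tate{T}\to B\tate{T}\to 0
$$
is exact.  By Lemma~\ref{lem:closed}, multiplication by $gT-f$ is
injective on each term and its cokernels are the localizations under
consideration.  It remains to apply the snake lemma.

(b) By (a), (S2) and the open mapping theorem, $A\tate{f/g}$ is again
the fibre product of a perfectoid diagram with surjective $d$.  In
particular, it is uniform.  So it suffices to check that any rational
subset
$$
U=\{|f_{1}|\leq|g|,\dots,|f_{n}|\leq|g|\}\subset\Spa(A,A^{+})
$$
is reached by finitely many localizations of this type.  Since
$f_{1},\dots,f_{n},g$ generate the unit ideal, there is
$c\in K^{\times}$ with $|c|\leq|g|$ on $U$.  We first localize to
$\{|c|\leq|g|\}$.  Then $g$ is a unit, and we may impose the conditions
$|f_{i}|\leq|g|$ one after the other.
\end{proof}

\begin{theorem}\label{thm:gap}
For a perfectoid diagram, the following conditions are equivalent:
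\begin{itemize}
\item[(a)] $Q$ is killed by some $c\in K^{\circ}$ with $|c|>\omega^{p}$;
\item[(b)] $d^{\flat}$ is surjective;
\item[(c)] $Q$ is killed by $\m$.
\end{itemize}
When they hold, the fibre product $A$ is perfectoid.
\end{theorem}

\begin{proof}
(a)$\Rightarrow$(b).  Multiplying $c$ by a unit, we may assume that
$c=\pi^{\sharp}$ with $\pi\in K^{\flat\circ}$.  Set $\gamma=|c|$ and
$\gamma'=|p|\gamma^{1/p}$, so that $\omega^{p}<\gamma'<\gamma$.  Let
$\xi\in B^{\flat\circ}$ and write
$$
c\,\xi^{\sharp}=d(g_{1},g_{2}),\qquad g_{i}\in B_{i}^{\circ}.
$$
By Lemma~\ref{lem:lift}, there are $a_{i}\in B_{i}^{\flat\circ}$ with
$\norm{g_{i}-a_{i}^{\sharp}}\leq\gamma'$.  Set
$$
z=d^{\flat}(a_{1},a_{2})
\qquad\text{and}\qquad
w=d(a_{1}^{\sharp},a_{2}^{\sharp}).
$$
Then $\norm{w-c\,\xi^{\sharp}}\leq\gamma'$ and hence
$\norm{w}\leq\gamma$.  Moreover, Lemma~\ref{lem:additive}, applied to
$z$ and to the image of $a_{2}$ in $B^{\flat}$, shows that
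$$
\norm{w-z^{\sharp}}\leq|p|\rho^{1/p}
\qquad\text{where }\rho=\max(\gamma,\norm{z}).
$$
If we had $\norm{z}>\gamma$, this and~\eqref{eq:contract} would give
$\norm{w}=\norm{z}>\gamma$.  Thus $\norm{z}\leq\gamma$, and we obtain
$\norm{z^{\sharp}-c\,\xi^{\sharp}}\leq\gamma'$.  The number
$\theta=\gamma'/\gamma$ satisfies $|p|\leq\theta<1$.  Since $\sharp$ is
additive modulo $p$ on $B^{\flat\circ}$, we get
$$
\norm{z/\pi-\xi}\leq
\max\bigl(|p|,\norm{(z/\pi)^{\sharp}-\xi^{\sharp}}\bigr)\leq\theta.
$$
By Lemma~\ref{lem:approx}, $d^{\flat}$ is surjective.

(b)$\Rightarrow$(c).  We use the Frobenius argument
of~\cite[\S~6]{Scholze12}.  By the open mapping theorem, there is
$\pi\in K^{\flat}$ with $0<|\pi|<1$ and
$$
\pi B^{\flat\circ}\subset
d^{\flat}(B_{1}^{\flat\circ}\oplus B_{2}^{\flat\circ}).
$$
The three algebras being perfect, this remains true with $\pi$ replaced
by $\pi^{1/p^{n}}$.  Setting $c_{n}=(\pi^{1/p^{n}})^{\sharp}$ and using
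(S1), we get
$$
c_{n}B^{\circ}\subset d(B_{1}^{\circ}\oplus B_{2}^{\circ})+pB^{\circ}.
$$
By Lemma~\ref{lem:approx}, $c_{n}$ kills $Q$ as soon as $|c_{n}|>|p|$.
Since $|c_{n}|\to 1$, (c) follows.

The implication (c)$\Rightarrow$(a) is clear.

Finally, assume (c) and fix $\varpi\in K$ with $|p|^{1/p}<|\varpi|<1$.
Let $g=(g_{1},g_{2})\in A^{\circ}$ and choose $h_{i}\in B_{i}^{\circ}$
with $h_{i}^{p}\equiv g_{i}$ modulo $p$.  Then
$d(h_{1},h_{2})^{p}\in pB^{\circ}$, so that
$d(h_{1},h_{2})\in\varpi\m B^{\circ}$.  By (c), there are
$b_{i}\in B_{i}^{\circ}$ with $d(h_{1},h_{2})=\varpi\,d(b_{1},b_{2})$.
The element
$$
h=(h_{1}-\varpi b_{1},\,h_{2}-\varpi b_{2})
$$
belongs to $A^{\circ}$ and $g-h^{p}\in\varpi^{p}A^{\circ}$.  Iterating,
we find $h_{(k)}\in A^{\circ}$ such that
$$
g=\sum_{k\geq 0}\varpi^{pk}h_{(k)}^{p}\equiv
\Bigl(\sum_{k\geq 0}\varpi^{k}h_{(k)}\Bigr)^{p}\mod pA^{\circ}.
$$
Since $A$ is uniform, it is perfectoid.
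\end{proof}

\begin{remark}\label{rem:mv}
Let $X$ be a perfectoid space over $K$ which is the union of two open
subsets $U_{1}$, $U_{2}$ such that $U_{1}$, $U_{2}$ and $U_{1}\cap U_{2}$
are affinoid perfectoid.  The restriction maps form a perfectoid
diagram.  By (S2) and the Mayer-Vietoris sequence, we have
$$
H^{1}(X,\O_{X})\simeq\operatorname{coker}d,\qquad
H^{1}(X^{\flat},\O_{X^{\flat}})\simeq\operatorname{coker}d^{\flat},
$$
and $H^{k}(X,\O_{X})=0$ for $k\geq 2$.  Since
$\m R^{\circ}\subset R^{+}\subset R^{\circ}$ for any affinoid perfectoid
$\Spa(R,R^{+})$, the same sequence shows that $H^{1}(X,\O_{X}^{+})$ and
$Q$ are isomorphic up to modules killed by $\m$.
\end{remark}

\begin{corollary}\label{cor:gap}
Let $A$ be a stably uniform $K$-algebra such that $X=\Spa(A,A^{+})$ is
the union of two affinoid perfectoid rational subsets.  If
$H^{1}(X,\O_{X}^{+})$ is killed by some $c\in K^{\circ}$ with
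$|c|>\omega^{p}$, then $A$ is perfectoid.
\end{corollary}

\begin{proof}
Since $\O_{X}$ is a sheaf, $A$ is the fibre product of the diagram of
Remark~\ref{rem:mv}.  The defect of this diagram is killed by $c\,\m$,
and Theorem~\ref{thm:gap} applies.
\end{proof}

\section{A gluing theorem on the Berkovich spectrum}

In this section, $A$ is a stably uniform $K$-algebra and
$X=\Spa(A,A^{+})$.  The proof of the next result imitates the use of
weights in the solution of Cousin problems in complex analysis.

\begin{proposition}\label{prp:overlap}
Let $f\in A$ and let $r\in|K^{\times}|$ with $r>1$.  If the rational
subsets $\{|f|\leq r\}$ and $\{|f|\geq 1\}$ are affinoid perfectoid,
then $A$ is perfectoid.
\end{proposition}

\begin{proof}
Write $X[a,b]=\{a\leq|f|\leq b\}$, where $a=0$ and $b=\infty$ are
allowed.  The algebra $A$ is the fibre product of the perfectoid diagram
$$
\O_{X}(X[0,1])\to\O_{X}(X[1,1])\leftarrow\O_{X}(X[1,\infty]).
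$$
By Theorem~\ref{thm:gap}, it suffices to show that its defect $Q$ is
killed by $\m$.

Fix $\epsilon=p^{-n}$ and $\kappa>1$ with $\kappa^{2}<r^{\epsilon}$.  By
(S3), there is a unit $h$ of $\O_{X}(X[1,\infty])$ such that
$|h|=|f|^{\epsilon}$ on the Berkovich spectrum; one takes
$h=(a^{\epsilon})^{\sharp}$.  By (S2) and Remark~\ref{rem:mv}, if an
affinoid perfectoid space is the union of two rational subsets, any
function $g$ on their intersection is a sum of functions on each of
them, of norms at most $\kappa\norm{g}$.  We use this fact twice.

Let $g\in\O_{X}(X[1,1])$ with $\norm{g}\leq 1$.  Working in $X[0,r]$, we
write
$$
g=u+v,\qquad u\in\O_{X}(X[0,1]),\quad v\in\O_{X}(X[1,r]),
$$
with $\norm{u},\norm{v}\leq\kappa$.  The restriction of $v/h$ to
$X[r,r]$ has norm at most $\kappa r^{-\epsilon}$.  Working in
$X[1,\infty]$, we write it as
$$
v'+v'',\qquad v'\in\O_{X}(X[1,r]),\quad v''\in\O_{X}(X[r,\infty]),
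$$
with $\norm{v'},\norm{v''}\leq\kappa^{2}r^{-\epsilon}$.  The functions
$v-hv'$ and $hv''$ agree on $X[r,r]$.  They define
$w\in\O_{X}(X[1,\infty])$ with
$$
\norm{w}\leq C=\kappa^{2}\max(1,\norm{f})^{\epsilon}.
$$
On $X[1,1]$, we have $g-u-w=hv'$, and this function has norm at most
$\kappa^{2}r^{-\epsilon}<1$.  By Lemma~\ref{lem:approx}, $Q$ is killed
by any scalar of absolute value at most $1/C$.  Since $C\to 1$ when
$n\to\infty$, the proof is complete.
\end{proof}

\begin{theorem}\label{thm:berkovich}
Assume that, for any $\nu\in\M(A)$, there is an affinoid perfectoid
rational subset $U$ of $X$ such that $\M(\O_{X}(U))$ is a neighborhood
of $\nu$ in $\M(A)$.  Then $A$ is perfectoid.
\end{theorem}

\begin{proof}
Let $\nu$ and $U=\{|h_{1}|\leq|h_{0}|,\dots,|h_{k}|\leq|h_{0}|\}$ be as
in the statement.  By the definition of the topology of $\M(A)$, there
are finitely many $f_{i},g_{j}\in A$ with
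$|f_{i}(\nu)|<1<|g_{j}(\nu)|$ such that the rank one points of
$$
V_{\nu}=\{|f_{i}|\leq 1,\ |g_{j}|\geq 1\text{ for all }i,j\}
$$
lie in $U$.  In the uniform algebra $\O_{X}(V_{\nu})$, the element
$h_{0}$ is therefore a unit and the $h_{l}/h_{0}$ are power-bounded.
Hence $\O_{X}(V_{\nu})=\O_{X}(V_{\nu}\cap U)$ is perfectoid.

Choose $r\in|K^{\times}|$ with $r>1$, $|f_{i}(\nu)|<1/r$ and
$|g_{j}(\nu)|>r$.  The open sets
$$
V'_{\nu}=\{|f_{i}|<1/r,\ |g_{j}|>r\text{ for all }i,j\}
$$
cover the compact space $\M(A)$.  We extract a finite subcovering and
list, for each $\nu$ occurring in it, the coverings
$$
X=\{|f_{i}|\leq 1\}\cup\{|f_{i}|\geq 1/r\},\qquad
X=\{|g_{j}|\leq r\}\cup\{|g_{j}|\geq 1\}.
$$
This gives $N$ coverings of $X$.  Up to a rescaling of the function,
each of them has the form considered in Proposition~\ref{prp:overlap}.

For $0\leq n\leq N$, call $n$-cell an intersection of one member of each
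of the first $n$ coverings.  A non-empty $N$-cell contains a rank one
point, which lies in one of the chosen $V'_{\nu}$.  For this $\nu$, the
members defining the cell must be $\{|f_{i}|\leq 1\}$ and
$\{|g_{j}|\geq 1\}$.  So the cell is a rational subset of $V_{\nu}$, and
it is affinoid perfectoid.  By Proposition~\ref{prp:overlap} and
decreasing induction on $n$, all $n$-cells are affinoid perfectoid.  The
case $n=0$ is the theorem.
\end{proof}

\section{An automorphism of a perfectoid torus}

Let $\Gamma$ be the multiplicative group of monomials
$$
x^{\alpha}y^{\beta}s_{1}^{\gamma_{1}}s_{2}^{\gamma_{2}}\cdots
$$
whose exponents belong to $\Z[1/p]$ and are almost all zero.  If $\Delta$
is a submonoid of $\Gamma$ which is stable under $p$-th roots, we denote
by $K\tate{\Delta}$ the Banach algebra of the series
$\sum_{m\in\Delta}b_{m}m$ whose coefficients $b_{m}\in K$ tend to zero,
with the norm $\max|b_{m}|$.  This norm is multiplicative since $\Gamma$
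is torsion-free, and the unit ball reduces modulo $p$ to
$(K^{\circ}/p)[\Delta]$.  So, as in~\cite[Proposition~5.20]{Scholze12},
$K\tate{\Delta}$ is perfectoid, its tilt is $K^{\flat}\tate{\Delta}$ and
$m^{\sharp}=m$ for $m\in\Delta$.  We set
$$
P=K\tate{\Gamma}.
$$
For $n\geq 0$, we denote by $P_{n}^{\flat}$ the closed subalgebra of
$P^{\flat}$ formed by the series which involve only
$x,y,s_{1},\dots,s_{n}$.

Fix $t\in K^{\flat}$ with $0<|t|<1$.  Fix also a sequence
$$
(e_{n},m_{n})\in\Z[1/p]_{>0}\times\Gamma\qquad(n\geq 1)
$$
which takes every value at least once and is such that
$m_{n}\in P_{n-1}^{\flat}$.  To get one, enumerate this countable set
and insert enough copies of $(1,1)$ before each term.

\begin{definition}\label{def:sigma}
The algebra $P^{\flat}$ being perfect, the formulas
$$
\sigma(x)=x,\qquad\sigma(y)=y,\qquad
\sigma(s_{n})=s_{n}\,(1+t^{e_{n}}m_{n}s_{n}^{-p})
$$
define a unique homomorphism from $\Gamma$ to the group of units of
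$P^{\flat\circ}$.  We still denote by $\sigma$ the continuous
$K^{\flat}$-algebra endomorphism of $P^{\flat}$ which extends it.
\end{definition}

Note that $\sigma$ is the identity on $P_{0}^{\flat}$ and maps each
$P_{n}^{\flat}$ into itself.

\begin{lemma}\label{lem:auto}
The map $\sigma$ is an isometric automorphism of $P^{\flat}$.
\end{lemma}

\begin{proof}
We have $\norm{\sigma(m)-m}<1$ for any $m\in\Gamma$.  Since the
coefficients of a series $b\neq 0$ tend to zero, it follows that
$\norm{\sigma(b)-b}<\nor{}\norm{b}$.  Hence $\sigma$ is an isometry, and
its image $I$ is a closed perfect subalgebra containing $P_{0}^{\flat}$.

Assume $P_{n-1}^{\flat}\subset I$.  The algebra
$L=P_{n-1}^{\flat}\tate{s_{n},s_{n}^{-1}}$ has a continuous
$P_{n-1}^{\flat}$-algebra endomorphism $u$ with
$u(s_{n})=\sigma(s_{n})$, and $u(L)\subset I$.  Since
$\norm{u(b)-b}\leq|t|^{e_{n}}\norm{b}$, the map $u$ is surjective.  Thus
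$L\subset I$.  As $I$ is closed and perfect, we get
$P_{n}^{\flat}\subset I$.  The union of the $P_{n}^{\flat}$ being dense,
$I=P^{\flat}$.
\end{proof}

\begin{proposition}\label{prp:charp}
Let $E:P^{\flat}\to P_{0}^{\flat}$ be the continuous linear projection
which kills every monomial involving one of the $s_{n}$.  Then
$$
E\circ\sigma=E.
$$
\end{proposition}

\begin{proof}
It suffices to show that $E(\sigma(m))=0$ if $m=m's_{n}^{\gamma}$ with
$n\geq 1$, $m'\in\Gamma\cap P_{n-1}^{\flat}$ and $\gamma\neq 0$.  Write
$\gamma=p^{k}l$ where $k,l\in\Z$ and $l$ is prime to $p$.  Since we are
in characteristic $p$, we have
\begin{align*}
\sigma(m)
&=\sigma(m')\,s_{n}^{\gamma}
  \bigl(1+(t^{e_{n}}m_{n})^{p^{k}}s_{n}^{-p^{k+1}}\bigr)^{l}\\
&=\sum_{i\geq 0}\binom{l}{i}\sigma(m')\,(t^{e_{n}}m_{n})^{p^{k}i}\,
  s_{n}^{p^{k}(l-pi)}.
\end{align*}
The coefficients of this series in $s_{n}$ belong to $P_{n-1}^{\flat}$,
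and $l-pi$ is never zero.  So every term is killed by $E$.
\end{proof}

By (S1), there is a unique automorphism of the $K$-algebra $P$ whose
tilt is $\sigma$.  We denote it by $\sigma^{\sharp}$.  It satisfies
$\sigma^{\sharp}(a^{\sharp})=\sigma(a)^{\sharp}$ for $a\in P^{\flat}$.
In particular, it fixes $x$ and $y$.

\begin{proposition}\label{prp:char0}
Let $S\subset P$ be the subalgebra of the series which involve neither
$x$ nor $y$.  For any $c\in K$ with $|c|<\omega^{p}$, we have
$$
cP^{\circ}\subset(\sigma^{\sharp}-1)(S^{\circ}).
$$
\end{proposition}

\begin{proof}
Since $\omega^{p}=|p|\omega$, we can choose $e\in\Z[1/p]_{>0}$ such that
$\tau=|t|^{e}$ satisfies
$$
\omega^{p}<\tau<\omega\qquad\text{and}\qquad|c|\leq|p|\tau.
$$
So we may assume that $c=p\,(t^{e})^{\sharp}$.  For each $m\in\Gamma$,
choose an index $n=n(m)$ with $(e_{n},m_{n})=(e,m)$ and set
$z=t^{e}ms_{n}^{-p}\in P^{\flat}$.  Then $\norm{z}=\tau$,
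$$
\sigma^{\sharp}(s_{n}^{p})=s_{n}^{p}\bigl((1+z)^{p}\bigr)^{\sharp}
\qquad\text{and}\qquad
s_{n}^{p}\,pz^{\sharp}=cm.
$$
By Proposition~\ref{prp:power}, there is $\theta<1$, independent of $m$,
such that
$$
\norm{(\sigma^{\sharp}-1)(s_{n(m)}^{p})-cm}\leq\theta|c|.
$$
Hence, for any $b=\sum_{m}b_{m}m$ in $P^{\circ}$, the element
$g=\sum_{m}b_{m}s_{n(m)}^{p}$ of $S^{\circ}$ satisfies
$$
\norm{(\sigma^{\sharp}-1)(g)-cb}\leq\theta|c|.
$$
We conclude by Lemma~\ref{lem:approx}.
\end{proof}

\section{The counterexample}

Let $\Gamma_{1}$ (resp.\ $\Gamma_{2}$) be the submonoid of $\Gamma$
defined by $\beta\geq 0$ (resp.\ $\alpha\geq 0$).  We consider the
perfectoid diagram
\begin{equation}\label{eq:diagram}
B_{1}=K\tate{\Gamma_{1}}\xrightarrow{j_{1}}B=P
\xleftarrow{j_{2}}B_{2}=K\tate{\Gamma_{2}}
\end{equation}
where $j_{1}$ is the inclusion and $j_{2}$ is the restriction of
$\sigma^{\sharp}$.  From now on, $A$ denotes its fibre product
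$$
A\simeq B_{1}\cap\sigma^{\sharp}(B_{2})\subset P.
$$
This algebra contains $x$ and $y$.

\begin{lemma}\label{lem:cokernels}
For the diagram~\eqref{eq:diagram}, the following holds.
\begin{itemize}
\item[(a)]
The defect $Q$ is killed by any $c\in K$ with $|c|<\omega^{p}$.  In
particular, $d$ is surjective.
\item[(b)]
The monomials $x^{\alpha}y^{\beta}$ with $\alpha,\beta<0$ are linearly
independent in the cokernel of $d^{\flat}$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $S\subset B_{1}\cap B_{2}$ and
$d(-g,-g)=(\sigma^{\sharp}-1)(g)$ for $g\in S$.  So (a) follows from
Proposition~\ref{prp:char0}.  By Proposition~\ref{prp:charp}, we have
$$
E(d^{\flat}(b_{1},b_{2}))=E(b_{1})-E(b_{2})
$$
for $b_{i}\in B_{i}^{\flat}$.  No monomial $x^{\alpha}y^{\beta}$ with
$\alpha,\beta<0$ occurs in the right-hand side.  This proves (b).
\end{proof}

\begin{proposition}\label{prp:charts}
The elements $x$ and $y$ generate the unit ideal of $A$, and there are
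isomorphisms of Banach $A$-algebras
$$
A\tate{y/x}\simeq B_{1},\qquad
A\tate{x/y}\simeq B_{2},\qquad
A\tate{y/x}\tate{x/y}\simeq B.
$$
\end{proposition}

\begin{proof}
Choose $b_{1}\in B_{1}$ and $b_{2}\in B_{2}$ with
$d(b_{1},b_{2})=x^{-1}y^{-1}$.  The pairs
$$
u=(x^{-1}-yb_{1},\,-yb_{2})
\qquad\text{and}\qquad
v=(xb_{1},\,y^{-1}+xb_{2})
$$
are in the kernel of $d$, and $xu+yv=1$.

In $B_{1}$ and in $B$, the element $x$ is a unit and $y/x$ is
power-bounded.  Therefore $B_{1}\tate{y/x}=B_{1}$ and $B\tate{y/x}=B$.
In $B_{2}$, both $y$ and $y^{-1}$ are power-bounded.  So
$B_{2}\tate{y/x}$ is the universal Banach $B_{2}$-algebra in which $x$
has a power-bounded inverse, namely $K\tate{\Gamma}$.  Under this
identification, $j_{2}$ induces the isomorphism $\sigma^{\sharp}$.  The
exact sequence of Proposition~\ref{prp:stablyuniform} thus reads
$$
0\to A\tate{y/x}\to B_{1}\oplus P
\xrightarrow{(j_{1},\,-\sigma^{\sharp})}P\to 0,
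$$
and it shows that $A\tate{y/x}\to B_{1}$ is an isomorphism.  In the same
way, $B_{2}\tate{x/y}=B_{2}$, $B\tate{x/y}=B$ and $j_{1}$ induces an
isomorphism $B_{1}\tate{x/y}\simeq B$.  This gives the two other
formulas.
\end{proof}

\begin{theorem}\label{thm:main}
Let $K$ be any perfectoid field of characteristic zero and let $A$ be
the Banach $K$-algebra defined above.  Let $A^{+}$ be any open
integrally closed $K^{\circ}$-subalgebra of $A^{\circ}$ and set
$X=\Spa(A,A^{+})$.  Then,
\begin{itemize}
\item[(a)] $A$ is stably uniform and $\O_{X}$ is a sheaf;
\item[(b)] $X$ is a perfectoid space, covered by the two affinoid
perfectoid rational subsets
$$
U_{1}=\{|y|\leq|x|\}\qquad\text{and}\qquad U_{2}=\{|x|\leq|y|\};
$$
\item[(c)] $H^{k}(X,\O_{X})=0$ for $k>0$, whereas
$H^{1}(X^{\flat},\O_{X^{\flat}})$ has infinite dimension;
\item[(d)] $A$ is not perfectoid;
\item[(e)] $H^{1}(X,\O_{X}^{+})$ is killed by every $c\in K^{\circ}$
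with $|c|<|p|^{p/(p-1)}$ and by no $c\in K^{\circ}$ with
$|c|>|p|^{p/(p-1)}$.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:cokernels} and Proposition~\ref{prp:stablyuniform},
$A$ is stably uniform.  Hence $\O_{X}$ is a sheaf
by~\cite{BV18,Mihara16}.  Part (b) follows from
Proposition~\ref{prp:charts}, which shows moreover that the diagram
associated to the covering $X=U_{1}\cup U_{2}$ is~\eqref{eq:diagram}.
So (c) follows from Remark~\ref{rem:mv} and Lemma~\ref{lem:cokernels}.

If $A$ were perfectoid, $X^{\flat}$ would be affinoid perfectoid and
(S2) would give $H^{1}(X^{\flat},\O_{X^{\flat}})=0$.  This proves (d).

The first half of (e) is a consequence of Lemma~\ref{lem:cokernels} and
Remark~\ref{rem:mv}, since the inequality is strict and $|K^{\times}|$
is dense.  The second half follows from (d) and
Corollary~\ref{cor:gap}.
\end{proof}

\begin{corollary}
Over any perfectoid field $F$ of characteristic $p$, there is a
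quasi-compact quasi-separated perfectoid space $Y$ with the following
properties.
\begin{itemize}
\item[(a)] We have $H^{1}(Y,\O_{Y})\neq 0$, and $Y$ is not an affinoid
adic space.
\item[(b)] For every perfectoid field $K$ of characteristic zero and
every isomorphism $K^{\flat}\simeq F$, the untilt of $Y$ over $K$ is an
affinoid adic space.
\end{itemize}
\end{corollary}

\begin{proof}
The algebras $B_{i}^{\flat}=F\tate{\Gamma_{i}}$ and the automorphism
$\sigma$ of $F\tate{\Gamma}$ are defined without reference to $K$.  Let
$B_{1}^{\flat+}$ (resp.\ $B_{2}^{\flat+}$) be the smallest open
integrally closed subring of $B_{1}^{\flat}$ (resp.\ $B_{2}^{\flat}$)
containing $F^{\circ}$ and $y/x$ (resp.\ $x/y$).  Let $Y$ be obtained by
gluing the spaces $\Spa(B_{i}^{\flat},B_{i}^{\flat+})$ along their
rational subsets $\{|x|=|y|\}$ by means of $\sigma$.  The proof of
Lemma~\ref{lem:cokernels}~(b) shows that $H^{1}(Y,\O_{Y})\neq 0$.  Since
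the structure sheaf of an affinoid adic space over $F$ has no higher
cohomology~\cite[Theorem~2.4.23]{KL15}, we get (a).

Given $K$, apply Theorem~\ref{thm:main} with the smallest possible
$A^{+}$.  Then $\O_{X}^{+}(U_{1})$ (resp.\ $\O_{X}^{+}(U_{2})$) is the
smallest open integrally closed subring containing $K^{\circ}$ and $y/x$
(resp.\ $x/y$).  Its tilt is $B_{1}^{\flat+}$ (resp.\ $B_{2}^{\flat+}$)
by~\cite[Lemma~6.2]{Scholze12}.  Hence $X^{\flat}\simeq Y$.
\end{proof}

\begin{remark}
By Theorem~\ref{thm:berkovich}, some point of $\M(A)$ has no affinoid
perfectoid rational neighborhood, although it lies in an affinoid
perfectoid rational subset.  Such a point necessarily satisfies
$|x|=|y|$.  Our construction uses infinitely many variables, and we do
not know whether there is a counterexample of finite dimension.
\end{remark}

\end{document}
```

Typographical correction: in the proof of Lemma 4.2, delete the stray `\nor{}`, so that the inequality reads `\norm{\sigma(b)-b}<\norm{b}`.
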